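\documentclass[twoside]{article}

\usepackage[margin=2cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,microtype}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Lcb}{\Lambda_{cb}}
\newcommand{\Lwh}{\Lambda_{WH}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\large
\title{The range of the Cowling--Haagerup constant via multipliers on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Cowling--Haagerup constant of a group is the best bound, in the completely bounded
multiplier norm, for an approximate identity of its Fourier algebra.  The finite values
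computed so far are odd integers.  We show that every real number $\lambda\geq1$ is the
constant of a group with two generators, and of a II$_1$ factor, and that every rational
number $\lambda\geq1$ is the constant of a finitely presented group.  The basic examples
are formed by gluing $n$ copies of the integer Heisenberg group, in a cycle, onto $\Z^n$.
Their constant is exactly $n/(n-2)$, as is their weak Haagerup constant.  Both inequalities
are proved by working directly with the pairs of Hilbert space valued maps which appear in
Gilbert's theorem.

(2020) Subject classification: 43A22, 46L07 (Primary); 20E06, 20E08, 43A30, 46L10 (Secondary).
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a discrete group, with Fourier algebra $A(\Gamma)$.  By Gilbert's theorem
(see \cite{BF,J}), a function $f:\Gamma\rightarrow\mathbb C$ is a completely bounded
multiplier of $A(\Gamma)$ precisely when there are bounded maps $\alpha,\beta$ from $\Gamma$
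into a Hilbert space with
\[ f(s^{-1}t) = \big( \alpha(s) \big| \beta(t) \big) \qquad (s,t\in\Gamma). \]
The norm $\|f\|_{cb}$ is the least possible value of $\|\alpha\|_\infty\|\beta\|_\infty$.
Daws \cite{daws} calls such $(\alpha,\beta)$ an \emph{invariant pair}, and shows that this
description, norm included, survives for all locally compact quantum groups.

Much of the interest in these multipliers comes from asking how small an invariant pair
can be if $f$ is to approximate the constant function $1$.  The \emph{Cowling--Haagerup
constant} $\Lcb(\Gamma)\in[1,\infty]$ is the infimum of those $C$ for which $1$ is a
pointwise limit of finitely supported functions with $\|f\|_{cb}\leq C$.  Allowing functions
which vanish at infinity gives Knudby's \emph{weak Haagerup constant}
$\Lwh(\Gamma)\leq\Lcb(\Gamma)$, see \cite{knudby}.  Haagerup showed in \cite{haa} that
$\Lcb(\Gamma)$ depends only on the von Neumann algebra $VN(\Gamma)$.

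Cowling and Haagerup \cite{ch} computed that lattices in $Sp(m,1)$ have constant $2m-1$,
and that lattices in $F_{4(-20)}$ have constant $21$.  The remaining simple Lie groups give
$1$ or $\infty$, and more general Lie groups give products of these numbers \cite{cdsw}.
Hyperbolic groups have a finite constant \cite{oz1}, but its value is in general unknown.
As far as we are aware, every finite value which has been determined, for a group or for a
II$_1$ factor, is an odd integer, and it was not known whether the constant can lie strictly
between $1$ and $3$.

In this paper we determine the range of $\Lcb$: it is the whole of $[1,\infty]$.  For
$n\geq3$, and with indices read modulo $n$, consider the finitely presented group
\[ \Gamma_n = \big\langle a_1,\ldots,a_n,b_1,\ldots,b_n \ \big|\ a_ia_j=a_ja_i,\quad
b_ia_i=a_ib_i,\quad b_ia_{i+1}b_i^{-1}=a_ia_{i+1} \big\rangle. \]
The $a_i$ generate $\Z^n$, and each triple $a_i,a_{i+1},b_i$ generates a Heisenberg group.
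Our main result, Theorem~\ref{thm:main}, is that
\[ \Lcb(\Gamma_n) = \Lwh(\Gamma_n) = \frac{n}{n-2}. \]
For example, $\Lcb(\Gamma_4)=2$ and $\Lcb(\Gamma_6)=3/2$.  From this we deduce, in
Theorem~\ref{thm:range}, that every rational $\lambda\geq1$ is attained by a finitely
presented group, and every real $\lambda\geq1$ by a group with two generators.  The same
range occurs for II$_1$ factors.

The number $n/(n-2)$ has a simple origin.  A measure on the dual torus $\T^n$, concentrated
near $0$, can be almost invariant for $b_i$ only by living where $|x_i|\ll|x_{i+1}|$.
These $n$ conditions are cyclic, so no probability measure satisfies them all.  However,
$b_i$ sees only the marginal on the coordinates $x_i,x_{i+1}$, and for a \emph{signed}
measure the unwanted parts of the marginals can cancel.  At any generic point, between $1$
and $n-1$ of the inequalities $|x_i|<|x_{i+1}|$ fail, and this puts the least total variation
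of such a signed measure at $n/(n-2)$.  In Section~\ref{sec:upper} we extend the signed
measure to a multiplier of the whole group at no cost in norm.  In Section~\ref{sec:lower}
we show that no other multiplier does better.

The closest earlier work known to us is that of Cornulier and Valette \cite{cv}.  They treat
finite graphs of groups $\Z^n$ in which the edge groups have finite index, and there the
constant is always $1$ or $\infty$.  Our edge groups have infinite index.  We borrow several
ideas.  Building Gilbert's maps from rays towards an end of a tree is a well-established
technique, see \cite{szwarc,bp,hss}.  Making the maps equivariant for an amenable subgroup,
and then studying spectral measures, is in the spirit of Ozawa's paper \cite{oz2}, and our
use of shears on a torus comes from the usual proof of relative property~(T) for
$\Z^2\rtimes SL_2(\Z)$, see \cite{burger}.  The passage to two generators is a variant of
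the wreath product embedding of \cite{nn}, in the form of a diagonal product as in \cite{bz}.

As in \cite{daws}, inner products are linear in the second variable.

\section{Multipliers and kernels}\label{sec:kernels}

Here we fix notation and collect some elementary facts; for background see
\cite[Chapter~12 and Appendix~D]{bo}.  Given a kernel $h:\Gamma\times\Gamma\rightarrow
\mathbb C$, let $\|h\|_S$ be the least value of $\|\alpha\|_\infty\|\beta\|_\infty$ over all
representations $h(s,t)=(\alpha(s)|\beta(t))$.  This is the Schur multiplier norm, and
$\|f\|_{cb}=\|h\|_S$ when $h(s,t)=f(s^{-1}t)$.  It is submultiplicative for the pointwise
product.  For bounded functions $u,v$ on $\Gamma$, the kernel $(u\otimes v)(s,t)=u(s)v(t)$
has norm $\|u\|_\infty\|v\|_\infty$.  For any maps $\phi,\psi$ from $\Gamma$ to a set, the
indicator of $\{\phi(s)=\psi(t)\}$ has norm at most $1$.

Let $U$ be a finite-dimensional real vector space, with some Euclidean norm.  For
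$\Phi\in C_c^\infty(U)$ write $\Phi(v)=\int_{U^*}e^{i\omega(v)}\hat\Phi(\omega)\,d\omega$,
and let $\|\Phi\|_A=\|\hat\Phi\|_1$ be the Fourier algebra norm.  This norm is preserved by
linear isomorphisms, is decreased by restriction to subspaces, and is multiplicative on
tensor products.  Factorising $\hat\Phi$ as a product of two $L^2$ functions gives
\begin{equation}\label{eq:fourier}
\Phi(y-x) = \big(\xi(x)\big|\eta(y)\big), \qquad
\|\xi(x)\|^2=\|\eta(y)\|^2=\|\Phi\|_A \qquad (x,y\in U).
\end{equation}
So for any maps $x,y:\Gamma\rightarrow U$, the kernel $\Phi(y(t)-x(s))$ has norm at most
$\|\Phi\|_A$.  If $x',y'$ are uniformly within $\epsilon$ of $x,y$, then estimating under
the integral sign gives
\begin{equation}\label{eq:perturb}
\big\| \Phi(y(t)-x(s)) - \Phi(y'(t)-x'(s)) \big\|_S
\leq 2\epsilon \int_{U^*} |\omega|\,|\hat\Phi(\omega)|\,d\omega.
\end{equation}

The next lemma will let us discard a few terms from an average, where the terms discarded
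may depend upon the point.

\begin{lemma}\label{lem:average}
Let $h_1,\ldots,h_M$ be kernels with $\|h_l\|_S\leq B$, and let $z_1,\ldots,z_M:\Gamma
\rightarrow\{0,1\}$.  Suppose that for each $s$, at most $P$ of the numbers $z_l(s)$ vanish.
Then
\[ \Big\| \frac1M\sum_{l=1}^M \big(1-z_l\otimes z_l\big)h_l \Big\|_S \leq 2B\sqrt{P/M}. \]
\end{lemma}
\begin{proof}
Represent $h_l$ by maps $\alpha_l,\beta_l$ bounded by $\sqrt B$, and write
$1-z_l\otimes z_l=(1-z_l)\otimes1+z_l\otimes(1-z_l)$.  The first term leads to the direct
sums $M^{-1/2}\big((1-z_l(s))\alpha_l(s)\big)_l$ and $M^{-1/2}\big(\beta_l(t)\big)_l$, of
norms at most $\sqrt{BP/M}$ and $\sqrt B$.  The second term is treated in the same way.
\end{proof}

We also need the following standard refinement of Gilbert's theorem; compare \cite{oz2}.

\begin{lemma}\label{lem:equivariant}
Let $N$ be an amenable subgroup of $\Gamma$, and let $\|f\|_{cb}\leq C$.  There are a unitary
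representation $\pi$ of $N$ and an invariant pair $(\alpha,\beta)$ for $f$, with both maps
bounded by $\sqrt C$, such that $\alpha(ms)=\pi(m)\alpha(s)$ and $\beta(ms)=\pi(m)\beta(s)$
for $m\in N$ and $s\in\Gamma$.
\end{lemma}
\begin{proof}
Start with any pair $(\alpha_0,\beta_0)$ for $f$ bounded by $\sqrt C$.  Take the vector
space with basis the symbols $\alpha(s),\beta(s)$, for $s\in\Gamma$.  Define the inner
product of two symbols to be the invariant mean, over $m\in N$, of the inner product of
the corresponding vectors $\alpha_0(ms),\beta_0(ms)$.  This form is positive semidefinite,
it is invariant under left translation by $N$, and $(\alpha(s)|\beta(t))=f(s^{-1}t)$.  Now
separate and complete.
\end{proof}

\subsection{Permanence}

From \cite[Section~1]{ch} we know that $\Lcb$ decreases on passing to a subgroup, that the
constant of a directed union is the supremum of the constants, and that
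$\Lcb(G\times H)=\Lcb(G)\Lcb(H)$.  Hence, for a restricted direct product,
\begin{equation}\label{eq:product}
\Lcb\Big(\bigoplus_k G_k\Big) = \prod_k \Lcb(G_k).
\end{equation}
The following is also known, but the proof is short.

\begin{lemma}\label{lem:quotient}
If $H$ is a normal subgroup of $G$, with $G/H$ amenable, then $\Lcb(G)=\Lcb(H)$.
\end{lemma}
\begin{proof}
Choose a section $\sigma:G/H\rightarrow G$ and a finite set $X\subseteq G/H$.  Given a
finitely supported function $f$ on $H$, define the finitely supported function
\[ \tilde f(g) = \frac1{|X|}\sum_{x\in X\cap g^{-1}X} f\big(\sigma(gx)^{-1}g\sigma(x)\big)
\qquad (g\in G). \]
With $h(s,z)=\sigma(z)^{-1}s\,\sigma(s^{-1}z)\in H$, we have
\[ \tilde f(s^{-1}t) = \frac1{|X|}\sum_{z\in G/H} 1_{sX}(z)\,1_{tX}(z)\,
f\big(h(s,z)^{-1}h(t,z)\big). \]
Taking a direct sum over $z$ shows that $\|\tilde f\|_{cb}\leq\|f\|_{cb}$.  If $X$ is a
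suitable F{\o}lner set, and then $f$ is close to $1$ on a large enough finite set, $\tilde f$
is close to $1$ on any given finite set.  So $\Lcb(G)\leq\Lcb(H)$, and the reverse inequality
holds for any subgroup.
\end{proof}

\section{HNN extensions of $\Z^n$}\label{sec:hnn}

Our construction of multipliers applies to a wider class of groups, which we now describe.
Let $V=\R^n$ and $N=\Z^n$.  For $1\leq i\leq d$, suppose given a decomposition
$V=E_i\oplus D_i$ with $N=(N\cap E_i)\oplus(N\cap D_i)$, and a linear automorphism
$\theta_i$ of $E_i$ which maps $N\cap E_i$ onto itself.  Let $p_i$ and $q_i$ be the
projections onto $E_i$ and $D_i$.  Form the HNN extension
\begin{equation}\label{eq:hnn}
\Gamma = \big\langle N, b_1,\ldots,b_d \ \big|\ b_i\,e\,b_i^{-1}=\theta_i(e)
\quad (e\in N\cap E_i) \big\rangle.
\end{equation}
We use additive notation inside $N$.  To treat inverses on the same footing, set
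$b_{-i}=b_i^{-1}$ and $\theta_{-i}=\theta_i^{-1}$, and let $E_{-i},D_{-i},p_{-i},q_{-i}$ be
$E_i,D_i,p_i,q_i$.

The group $\Gamma_n$ is the case where $d=n$, the $a_i$ are the standard basis, $E_i$ is
spanned by $a_i$ and $a_{i+1}$, $D_i$ is spanned by the other basis vectors, and
\[ \theta_i(xa_i+ya_{i+1}) = (x+y)a_i+ya_{i+1}. \]

The Bass--Serre tree of $\Gamma$ has vertex set $\Gamma/N$, with $gN$ joined to $gb_{\pm i}N$
for all $g$ and $i$.  Let $|g|$ be the distance from $N$ to $gN$.  An expression
\[ g = m_0 b_{i_1} m_1 \cdots b_{i_k} m_k \qquad (m_l\in N) \]
is \emph{reduced} if $k=|g|$.  By the normal form theorem (see \cite[Section~IV.2]{ls} or
\cite{serre}), the word $w=(i_1,\ldots,i_k)$ then depends only on $g$; we call it the
\emph{type} of $g$.  Furthermore, two reduced expressions for $g$ differ only by repeated
use of the rule $b_ie=\theta_i(e)b_i$, and exactly one of them has $m_l\in D_{i_l}$ for all
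$l\geq1$.

We linearise this as follows.  For any word $w=(i_1,\ldots,i_k)$, let $V_w$ be the quotient
of $V^{k+1}$ in which the coordinate maps $J_0,\ldots,J_k:V\rightarrow V_w$ are subject to
\[ J_l(e) = J_{l-1}(\theta_{i_l}e) \qquad (e\in E_{i_l},\ 1\leq l\leq k). \]
For each $0\leq j\leq k$, the map $J_j$ is injective, and
\begin{equation}\label{eq:split}
V_w = \bigoplus_{l<j} J_l(D_{i_{l+1}}) \ \oplus\ J_j(V) \ \oplus\ \bigoplus_{l>j} J_l(D_{i_l}).
\end{equation}
Indeed, moving the $E$-components towards position $j$ shows that these subspaces span.
The defining relations are independent, so the dimensions agree.

If $g$ has type $w$, then $[g]=\sum_l J_l(m_l)\in V_w$ does not depend on the reduced
expression.  In the coordinates \eqref{eq:split} with $j=0$, it is the list of integer vectors
in the normal form of $g$.  So a bounded subset of $V_w$ contains $[g]$ for only finitely
many $g$ of type $w$.

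\begin{definition}
A function $\Psi\in C_c^\infty(V)$ is \emph{$\delta$-compatible} if $\Psi(0)=1$ and
\[ \big\| \Psi\circ\theta_i - \Psi|_{E_i} \big\|_{A} \leq \delta \qquad (1\leq i\leq d), \]
where the norm is that of the Fourier algebra of $E_i$.
\end{definition}

The same inequality then holds for $\theta_{-i}$.  In the next lemma we make no attempt to
control the norm of $\Psi_w$.  It will turn out that only its restrictions matter.

\begin{lemma}\label{lem:extend}
Let $\Psi$ be $\delta$-compatible.  For each word $w$, of length $k$, there is
$\Psi_w\in C_c^\infty(V_w)$ with $\Psi_w(0)=1$ and $\|\Psi_w\circ J_l-\Psi\|_A\leq l\delta$
for $0\leq l\leq k$.
\end{lemma}
\begin{proof}
For the empty word take $\Psi$.  Now let $w$ be $w'$ followed by $i$, and suppose that
$\Psi_{w'}$ has been found.  By \eqref{eq:split} we have $V_w=V_{w'}\oplus J_k(D_i)$.  Choose
$U$ with $V_{w'}=J_k(E_i)\oplus U$.  Choose $\kappa\in C_c^\infty(D_i)$ and
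$\kappa'\in C_c^\infty(U)$, both equal to $1$ at the origin, with $\kappa$ positive definite.
For $e\in E_i$, $u\in U$ and $c\in D_i$ put
\[ \Psi_w(J_ke+u+J_kc) = \Psi_{w'}(J_ke+u)\kappa(c)
+ \big(\Psi(e+c)-\Psi(e)\kappa(c)\big)\kappa'(u). \]
Setting $c=0$ shows that $\Psi_w$ extends $\Psi_{w'}$, which deals with $l<k$.  Setting $u=0$
gives
\[ (\Psi_w\circ J_k-\Psi)(e+c) = \big(\Psi_{w'}(J_{k-1}\theta_ie)-\Psi(e)\big)\kappa(c), \]
which has norm at most $(k-1)\delta+\delta$.
\end{proof}

\subsection{Coordinates along rays}

Fix an end of the tree, and for each vertex $v$ let $v^+$ be the next vertex towards this end.
Choose a representative $\gamma_v$ of the coset $v$, and an index $i(v)$, such that
$\gamma_vb_{i(v)}^{-1}\in v^+$.  Then $\gamma_v=\gamma_{v^+}n_vb_{i(v)}$ for some $n_v\in N$.

For $s\in\Gamma$, let $v_0(s)=sN$ and $v_{j+1}(s)=v_j(s)^+$, and put $i_j(s)=i(v_j(s))$.
Suppressing $s$, define $m_j,c_j\in N$ by
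\[ s=\gamma_{v_0}m_0, \qquad c_j=q_{i_j}m_j, \qquad m_{j+1}=n_{v_j}+\theta_{i_j}p_{i_j}m_j. \]
Then $\gamma_{v_j}m_j=\gamma_{v_{j+1}}m_{j+1}b_{i_j}c_j$, and so by induction
\begin{equation}\label{eq:ray}
s = \gamma_{v_j}\,m_j\,b_{i_{j-1}}c_{j-1}\cdots b_{i_0}c_0.
\end{equation}
Thus $c_j(s)$ is the part of $s$ which is left behind on crossing the $j$th edge of its ray.
Define
\[ \Delta_{jk}(s,t) = m_k(t)-m_j(s), \]
and let $I_{jk}(s,t)$ be the indicator that $v_j(s)=v_k(t)$, with $I_{jk}=0$ if $j$ or $k$ is
negative.  Any two rays eventually merge, and $I_{jk}-I_{j-1,k-1}$ is the indicator that the
rays of $s$ and $t$ first meet at $v_j(s)=v_k(t)$.

\begin{lemma}\label{lem:rays}
Let $s,t\in\Gamma$ satisfy $v_j(s)=v_k(t)$, and let $i=i_j(s)=i_k(t)$.  Then:
\begin{enumerate}
\item $q_i\Delta_{jk}=c_k(t)-c_j(s)$ and $\Delta_{j+1,k+1}=\theta_ip_i\Delta_{jk}$;
\item if this is where the rays first meet, then $s^{-1}t$ has length $j+k$ and type
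\[ w=\big(-i_0(s),\ldots,-i_{j-1}(s),\,i_{k-1}(t),\ldots,i_0(t)\big), \]
and the decomposition \eqref{eq:split} of $[s^{-1}t]$ is
\[ Y = -\sum_{l<j}J_lc_l(s) + J_j\Delta_{jk} + \sum_{l<k}J_{j+k-l}\,c_l(t). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate from the recursion, as $n_v$ cancels.  For (2), the distance from $sN$
to $tN$ is $j+k$.  Applying \eqref{eq:ray} to $s$ and $t$ gives an expression for $s^{-1}t$
with $j+k$ letters $b_i$.  This expression is therefore reduced, and we read off $w$ and $Y$.
\end{proof}

\section{Constructing multipliers}\label{sec:upper}

In this section we extend compatible functions on $V$ to multipliers of $\Gamma$.  At a given
scale $R$, imagine following $s$ along its ray, and stopping the first time that $c_j(s)$ is
much larger than $R$.  The function $\Psi$ will be used just once on each ray, so that its norm
is paid just once.  This picture breaks down if some $c_j(s)$ is comparable to $R$, and we
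remove that difficulty by averaging over many scales.

\begin{theorem}\label{thm:upper}
Let $\Gamma$ be as in \eqref{eq:hnn}.  Suppose that for every $\delta>0$ there is a
$\delta$-compatible function $\Psi$ with $\|\Psi\|_A\leq C$.  Then $\Lcb(\Gamma)\leq C$.
\end{theorem}
\begin{proof}
Fix a finite set $X\subseteq\Gamma$ and $\epsilon>0$.  Choose $r\in(0,1)$ with
$r^{|g|}>1-\epsilon$ for $g\in X$, and then an integer $L\geq\max_{g\in X}|g|$ with
\begin{equation}\label{eq:chooseL}
2C(L+1)^2r^L<\epsilon.
\end{equation}
We shall choose $\delta$, and then integers $K$ and $M$, at the end of the proof.  Take $\Psi$
as in the hypothesis, and the functions $\Psi_w$ from Lemma~\ref{lem:extend}.  For $R>0$ define
\[ f_R(g) = r^{|g|}\,\Psi_w\big([g]/R\big) \qquad (g\text{ of type }w,\ |g|\leq L), \]
and $f_R(g)=0$ if $|g|>L$.  This function has finite support.  Our multiplier will be the
average $f$ of the functions $f_R$ over the $M$ scales $R=K^3,K^6,\ldots,K^{3M}$.

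Let $h_R(s,t)=f_R(s^{-1}t)$.  The formulas for $w$ and $Y$ in Lemma~\ref{lem:rays}(2) make
sense for all $s,t$.  Using them, put $h_R^{jk}(s,t)=\Psi_w(Y/R)$, so that
\begin{equation}\label{eq:hR}
h_R = \sum_{j+k\leq L} r^{j+k}\,(I_{jk}-I_{j-1,k-1})\,h_R^{jk}.
\end{equation}
For fixed $j,k$, the set $\Gamma\times\Gamma$ is a disjoint union of at most $(2d)^L$
rectangles on which $w$ is constant.  On each of these, $Y$ is a function of $t$ minus a
function of $s$.  By \eqref{eq:fourier}, we have $\|h_R\|_S\leq B$ for a constant $B$ which
depends on $L$ and the $\Psi_w$, but not on $R$.

Call $R$ \emph{critical} for $s$ if $R/K\leq|c_l(s)|\leq KR$ for some $l\leq L$.  Let $z_R(s)$
be $0$ in this case, and $1$ otherwise.  These intervals are disjoint for our $M$ scales, so at
most $L+1$ scales are critical for a given $s$.  By Lemma~\ref{lem:average},
\begin{equation}\label{eq:discard}
\|f\|_{cb} \leq \max_R \big\|(z_R\otimes z_R)h_R\big\|_S + 2B\sqrt{(L+1)/M}.
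\end{equation}

Now fix $R$.  For $0\leq j\leq L+1$, let $u_j(s)$ be $1$ if $z_R(s)=1$ and $|c_l(s)|<R/K$
for all $l<j$, and let it be $0$ otherwise.  For $0\leq j,k\leq L$ define
\[ P_{jk} = I_{jk}\,(u_j\otimes u_k)\,\Psi(\Delta_{jk}/R), \qquad
Q_{jk} = I_{jk}\,(u_{j+1}\otimes u_{k+1})\,\Psi(\Delta_{jk}/R). \]
These kernels have norm at most $C$.  We write $h\approx h'$ to mean that, for all large $K$,
\[ \|h-h'\|_S\leq A_1\delta+A_2/K. \]
Here $A_1$ may depend only on $L$ and $d$, while $A_2$ may also depend on the functions
$\Psi_w$; neither depends on $K$, $M$ or $R$.

We first claim that, for $j+k\leq L$,
\begin{equation}\label{eq:first}
(z_R\otimes z_R)\,h_R^{jk} \approx (u_j\otimes u_k)\,\Psi(\Delta_{jk}/R).
\end{equation}
It suffices to work on one rectangle, where $w$ is fixed.  If $z_R(s)z_R(t)=1$ but
$u_j(s)u_k(t)=0$, then one of the vectors $c_l(s),c_l(t)$ occurring in $Y$ has length
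greater than $KR$.  The sum \eqref{eq:split} is direct, so for large $K$ the point $Y/R$ lies
outside the support of $\Psi_w$.  Thus the left side of \eqref{eq:first} is
$(u_j\otimes u_k)\Psi_w(Y/R)$.  Where $u_j(s)u_k(t)=1$, all of these vectors have length less
than $R/K$.  So by \eqref{eq:perturb} we may replace $\Psi_w(Y/R)$ by
$\Psi_w(J_j\Delta_{jk}/R)$, at a cost of $O(1/K)$.  By Lemma~\ref{lem:extend} and
\eqref{eq:fourier}, we may replace this by $\Psi(\Delta_{jk}/R)$, at a cost of $L\delta$.
This proves the claim.

Next, for $0\leq j,k<L$ we claim that
\begin{equation}\label{eq:second}
I_{jk}\,(u_{j+1}\otimes u_{k+1})\,\Psi(\Delta_{j+1,k+1}/R) \approx Q_{jk}.
\end{equation}
Split according to the value $i=i_j(s)=i_k(t)$.  By Lemma~\ref{lem:rays}(1), the left side
involves $\Psi(\theta_ip_i\Delta_{jk}/R)$.  By compatibility, we may replace this by
$\Psi(p_i\Delta_{jk}/R)$, at a cost of $\delta$.  The vectors $p_im_j(s)$ and $p_im_k(t)$
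differ from $m_j(s)$ and $m_k(t)$ by $c_j(s)$ and $c_k(t)$, which here have length less than
$R/K$.  So \eqref{eq:perturb} gives \eqref{eq:second}.

Combining \eqref{eq:hR}, \eqref{eq:first} and \eqref{eq:second}, we obtain
\[ (z_R\otimes z_R)h_R \approx \sum_{j+k\leq L}r^{j+k}P_{jk}
- \sum_{j+k\leq L-2}r^{j+k+2}Q_{jk}. \]
By \eqref{eq:chooseL}, the right side is within $\epsilon$, in norm, of
\[ H = \sum_{j,k=0}^L r^{j+k}\big(P_{jk}-r^2Q_{jk}\big). \]

It remains to show that $\|H\|_S\leq C$.  Put $d_j=u_j-u_{j+1}$, a function with values in
$\{0,1\}$.  If $d_j(s)=1$ then $|c_j(s)|>KR$.  Suppose that
$I_{jk}(s,t)d_j(s)u_{k+1}(t)=1$.  Then Lemma~\ref{lem:rays}(1) gives
$|q_i\Delta_{jk}|>(K-1/K)R$, so $\Psi(\Delta_{jk}/R)=0$ if $K$ is large.  The same is true
with the roles of $s$ and $t$ reversed.  So, on expanding
$u_j\otimes u_k=(d_j+u_{j+1})\otimes(d_k+u_{k+1})$, the cross terms vanish, and
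\[ P_{jk}-r^2Q_{jk} = I_{jk}\,\big(d_j\otimes d_k+(1-r^2)\,u_{j+1}\otimes u_{k+1}\big)\,
\Psi(\Delta_{jk}/R). \]
Let $\xi,\eta$ be the maps associated to $\Psi$ by \eqref{eq:fourier}.  In
$\ell^2(\Gamma/N)\otimes\mathbb C^2\otimes L^2(V^*)$ define
\[ \alpha(s) = \sum_{j=0}^L r^j\,\delta_{v_j(s)}\otimes
\big(d_j(s),\sqrt{1-r^2}\,u_{j+1}(s)\big)\otimes\xi\big(m_j(s)/R\big), \]
and define $\beta$ in the same way, using $\eta$.  Then $H(s,t)=(\alpha(s)|\beta(t))$.  The
vertices $v_j(s)$ are distinct, and so
\[ \|\alpha(s)\|^2 \leq C\sum_{j=0}^L r^{2j}\big(d_j(s)+(1-r^2)u_{j+1}(s)\big)
= C\sum_{j=0}^L\big(r^{2j}u_j(s)-r^{2j+2}u_{j+1}(s)\big) \leq C. \]
The same bound holds for $\beta$, and so $\|H\|_S\leq C$.

Returning to \eqref{eq:discard}, we have shown that for large $K$,
\[ \|f\|_{cb} \leq C+\epsilon+A_1\delta+A_2/K+2B\sqrt{(L+1)/M}. \]
Choose $\delta$ with $A_1\delta<\epsilon$.  This fixes the $\Psi_w$, and hence $A_2$ and $B$.
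Now take $K$ and $M$ so large that $\|f\|_{cb}\leq C+3\epsilon$.  As $\Psi_w(0)=1$ and all our
scales are at least $K^3$, we may also ensure that $|f-1|<2\epsilon$ on $X$.
\end{proof}

We now write down the signed measure promised in the introduction, by means of its Fourier
transform.

\begin{proposition}\label{prop:upper}
For $n\geq3$ we have $\Lcb(\Gamma_n)\leq n/(n-2)$.
\end{proposition}
\begin{proof}
Fix a positive definite $\phi\in C_c^\infty(\R)$ with $\phi(0)=1$.  For $\rho>1$ and
$\ell\in\R^n$ let
\[ \Phi_\ell\Big(\sum_j x_ja_j\Big) = \prod_{j=1}^n\phi\big(\rho^{\ell_j}x_j\big), \]
so that $\|\Phi_\ell\|_A=\Phi_\ell(0)=1$.  The restriction of $\Phi_\ell$ to $E_i$ depends only
on $\ell_i$ and $\ell_{i+1}$.  After rescaling both variables,
$\Phi_\ell\circ\theta_i-\Phi_\ell|_{E_i}$ becomes
\[ \phi\big(x+\rho^{\ell_i-\ell_{i+1}}y\big)\phi(y)-\phi(x)\phi(y). \]
If $\ell_i<\ell_{i+1}$, then this tends to $0$ in $A(\R^2)$ as $\rho\rightarrow\infty$, because
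$SL_2(\R)$ acts continuously on $L^1(\R^2)$.  In this case, say that $\ell$ is \emph{good}
at $i$.

Let $\ell^0=(-1,-2,\ldots,-n)$, which is good at $n$.  For $1\leq k\leq n-1$ define $\ell^k$,
with subscripts modulo $n$, by
\[ \ell^k_{k+1+j} = -k-1+\frac{j}{n-1} \qquad (0\leq j\leq n-1). \]
Then $\ell^k$ is good at every $i\not=k$, and it agrees with $\ell^0$ in positions $k$ and
$k+1$.  Put
\[ \Psi = \frac1{n-2}\Big( \sum_{k=1}^{n-1}\Phi_{\ell^k} - \Phi_{\ell^0} \Big). \]
Then $\Psi(0)=1$ and $\|\Psi\|_A\leq n/(n-2)$.  On $E_n$ every term is good.  On $E_i$, for
$i<n$, the terms $\Phi_{\ell^i}$ and $\Phi_{\ell^0}$ cancel, and the others are good.  So $\Psi$
is $\delta$-compatible for large $\rho$, and Theorem~\ref{thm:upper} applies.
\end{proof}

\section{Bounding multipliers from below}\label{sec:lower}

An arbitrary multiplier of $\Gamma_n$ need not restrict to a compatible function on $N$, and
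we cannot average over all of the $b_i$ at once, as they generate a free group.  However, we
can push $\alpha$ to infinity along one $b_i$, and $\beta$ along another.  This removes two of
the $n$ errors, and it causes a loss of norm which exactly pays for the other $n-2$.

We first extract a limiting object.  In this section $i$ runs over $1,\ldots,n$.

\begin{proposition}\label{prop:limit}
Let $(f_\nu)$ be a sequence in $c_0(\Gamma_n)$ with $\|f_\nu\|_{cb}\leq C$, converging pointwise
to $1$.  There are a Hilbert space, maps $\alpha,\beta$ from $\Gamma_n$ into it which are bounded
by $\sqrt C$, and positive contractions $F_i$ and $G_{i,k}$, for $k\in\Z$, such that:
\begin{enumerate}
\item $(\alpha(s)|\beta(t))=1$ for all $s,t$;
\item $1\leq F_1+\cdots+F_n\leq n-1$;
\item $G_{i,k}\rightarrow0$ strongly as $|k|\rightarrow\infty$;
\item $(\alpha(s)|F_i\beta(t))=\big(\alpha(b_i^ks)\big|G_{i,k}\,\beta(b_i^kt)\big)$ for all
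$s,t,i$ and $k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:equivariant} to $f_\nu$ and $N$, giving $\pi_\nu,\alpha_\nu,\beta_\nu$.  By
the spectral theorem, $\pi_\nu$ extends to the bounded Borel functions on $\T^n$, where
$\T=\R/\Z$.  The complex measure
\[ \mu^\nu_{s,t}(\phi) = \big(\alpha_\nu(s)\big|\pi_\nu(\phi)\beta_\nu(t)\big) \]
has norm at most $C$ and Fourier transform $m\mapsto f_\nu(s^{-1}mt)$.  So for fixed $s,t$, it
converges weak$^*$ to the point mass at $0$.  The restriction of $\mu^\nu_{s,t}$ to the subgroup
$\{x_j=0\}$ has Fourier transform
\[ m\mapsto\lim_{K\rightarrow\infty}\frac1K\sum_{k=1}^K f_\nu\big(s^{-1}(m+ka_j)t\big)=0, \]
as $f_\nu\in c_0(\Gamma_n)$.  After projecting $\alpha_\nu$ and $\beta_\nu$ onto a spectral
subspace, which changes none of these measures, we may therefore suppose that $\pi_\nu$ is
carried by the set $\Omega$ where no coordinate vanishes.

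For a function $\phi$ on $\T^2$, write $\phi^{(i)}(x)=\phi(x_i,x_{i+1})$, and let
$T(x,y)=(x,x+y)$.  From the relation $b_i^{-k}eb_i^k=\theta_i^{-k}(e)$ we get
\begin{equation}\label{eq:covariant}
\mu^\nu_{b_i^ks,\,b_i^kt}\big((\phi\circ T^k)^{(i)}\big) = \mu^\nu_{s,t}\big(\phi^{(i)}\big)
\end{equation}
whenever $\phi$ is a character.  Hence this holds for every bounded Borel function $\phi$.

Write $|x|$ for the distance from $x\in\T$ to $0$.  Let $h(u)=\min(1,\max(0,\tfrac12+u))$ for
$u\in[-\infty,\infty]$, and define
\[ F(x,y) = h\big(\log(|x|/|y|)\big), \qquad F(0,0)=0. \]
Then $F$ is continuous away from the origin, and $F(x,y)\not=0$ implies that $|y|<2|x|$.
Suppose that $u_1,\ldots,u_n$ are real numbers with sum $0$.  If some $u_i\geq\frac12$, then
$\sum_ih(u_i)\geq1$.  Otherwise $\sum_ih(u_i)\geq\sum_i(\frac12+u_i)=n/2\geq1$.  As
$h(-u)=1-h(u)$, it follows that
\begin{equation}\label{eq:cyclic}
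1\leq\sum_{i=1}^nF^{(i)}\leq n-1 \qquad\text{on }\Omega.
\end{equation}

For $\epsilon>0$, choose a continuous $\chi_\epsilon:\T\rightarrow[0,1]$, equal to $1$ near $0$
and supported where $|x|\leq\epsilon$.  Put $F_\epsilon(x,y)=\chi_\epsilon(x)F(x,y)$.  Then
$F-F_\epsilon$ is continuous on $\T^2$ and vanishes at the origin.  By a diagonal argument, we
can find $\epsilon(\nu)\rightarrow0$ with
\begin{equation}\label{eq:cutoff}
\mu^\nu_{s,t}\big((F-F_{\epsilon(\nu)})^{(i)}\big)\rightarrow0 \qquad\text{for all }s,t,i.
\end{equation}
Suppose that $F_\epsilon\circ T^k$ and $F_\epsilon\circ T^l$ are both non-zero at $(x,y)$, where
$|k|,|l|\leq1/(4\epsilon)$.  Then $0<|x|\leq\epsilon$, and $|k-l|\,|x|=|(k-l)x|<4|x|$.  Hence
\begin{equation}\label{eq:wander}
\sum_{|k|\leq1/(4\epsilon)}F_\epsilon\circ T^k\leq4.
\end{equation}

Now take the ultraproduct of the Hilbert spaces along a free ultrafilter.  Let
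$\alpha,\beta,F_i$ and $G_{i,k}$ be the ultraproducts of $\alpha_\nu$, $\beta_\nu$,
$\pi_\nu(F^{(i)})$ and $\pi_\nu\big((F_{\epsilon(\nu)}\circ T^k)^{(i)}\big)$, respectively.
Then (1) is clear, (2) follows from \eqref{eq:cyclic}, and (4) follows from
\eqref{eq:covariant} and \eqref{eq:cutoff}.  By \eqref{eq:wander}, for any vector $\zeta$ we have
$\sum_k\|G_{i,k}\zeta\|^2\leq\sum_k(\zeta|G_{i,k}\zeta)\leq4\|\zeta\|^2$, which gives (3).
\end{proof}

\begin{lemma}\label{lem:loss}
With the notation of Proposition~\ref{prop:limit}, fix $i$ and $s_0,t_0\in\Gamma_n$.  Let $\xi$
and $\eta$ be the weak limits of $\alpha(b_i^ks_0)$ and $\beta(b_i^kt_0)$ along a common
subsequence $k\rightarrow\infty$.  Then:
\begin{enumerate}
\item $(\xi|F_i\beta(t))=0$ and $(\alpha(s)|F_i\eta)=0$ for all $s,t$;
\item $\|\xi\|^2+\|\eta\|^2\leq2C-4\,\big|(\alpha(s_0)|F_i\beta(t_0))\big|$.
\end{enumerate}
\end{lemma}
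\begin{proof}
By parts (4) and (3) of the proposition,
\[ \big|\big(\alpha(b_i^ks_0)\big|F_i\beta(t)\big)\big|
= \big|\big(G_{i,-k}\,\alpha(s_0)\big|\beta(b_i^{-k}t)\big)\big|
\leq \sqrt C\,\|G_{i,-k}\,\alpha(s_0)\|\rightarrow0. \]
This gives the first half of (1), and the second half is symmetric.

For (2), let $\xi_k=\alpha(b_i^ks_0)-\xi$ and $\eta_k=\beta(b_i^kt_0)-\eta$, which tend weakly
to $0$.  Then
\[ \limsup\big(\|\xi_k\|^2+\|\eta_k\|^2\big)\leq2C-\|\xi\|^2-\|\eta\|^2. \]
Part (1) of the proposition passes to weak limits in each variable, so
$(\xi_k|\eta_k)=1-1-1+1=0$.  As $G_{i,k}\xi$ and $G_{i,k}\eta$ tend to $0$ in norm, part (4)
shows that
\[ \big(\xi_k\big|(2G_{i,k}-1)\eta_k\big) = 2\big(\xi_k\big|G_{i,k}\eta_k\big)
\rightarrow 2\big(\alpha(s_0)\big|F_i\beta(t_0)\big). \]
Since $\|2G_{i,k}-1\|\leq1$, the left side has modulus at most
$\frac12(\|\xi_k\|^2+\|\eta_k\|^2)$, and (2) follows.
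\end{proof}

\begin{theorem}\label{thm:main}
For $n\geq3$ we have $\Lcb(\Gamma_n)=\Lwh(\Gamma_n)=n/(n-2)$.
\end{theorem}
\begin{proof}
Let $C>\Lwh(\Gamma_n)$.  By Proposition~\ref{prop:upper}, it suffices to show that
$C\geq n/(n-2)$.  As $\Gamma_n$ is countable, Proposition~\ref{prop:limit} applies.  Set
\[ c_l = \sup_{s,t}\big|(\alpha(s)|F_l\beta(t))\big| \qquad (1\leq l\leq n). \]
Choose $i\not=j$ so that $c_i$ and $c_j$ are the two largest of these numbers, and let
$c=\min(c_i,c_j)$.  Given $\epsilon>0$, apply Lemma~\ref{lem:loss} for $i$ and for $j$, each
time with $s_0,t_0$ attaining the supremum to within $\epsilon$.  This gives pairs
$(\xi^i,\eta^i)$ and $(\xi^j,\eta^j)$ with
\[ \big(\|\xi^i\|^2+\|\eta^j\|^2\big)+\big(\|\xi^j\|^2+\|\eta^i\|^2\big)\leq4C-8(c-\epsilon). \]
After possibly swapping $i$ and $j$, the vectors $\xi=\xi^i$ and $\eta=\eta^j$ satisfy
\[ \|\xi\|\,\|\eta\|\leq C-2c+2\epsilon. \]
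Taking weak limits one variable at a time, we see that $(\xi|\eta)=1$, that
$(\xi|F_i\eta)=(\xi|F_j\eta)=0$, and that $|(\xi|F_l\eta)|\leq c$ for the remaining $n-2$ values
of $l$.  By Proposition~\ref{prop:limit}(2), the operator $\frac n2-\sum_lF_l$ has norm at most
$\frac n2-1$.  Therefore
\[ \frac n2-(n-2)c \leq \Big|\Big(\xi\Big|\Big(\frac n2-\sum_lF_l\Big)\eta\Big)\Big|
\leq \Big(\frac n2-1\Big)(C-2c+2\epsilon). \]
The terms involving $c$ cancel.  Letting $\epsilon\rightarrow0$ gives $n\leq(n-2)C$.
\end{proof}

The presentation also makes sense for $n=2$, when it defines a semidirect product of $\Z^2$ by
a free group.  The argument of this section then ends with $2\leq0$, so that
$\Lwh(\Gamma_2)=\infty$.  This agrees with the known behaviour of $\Z^2\rtimes SL_2(\Z)$, see
\cite{haa,oz2,hk}.

\section{The range of the constant}

To obtain factors, we need to know that $\Gamma_n$ is ICC, meaning that its non-trivial
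conjugacy classes are infinite.

\begin{lemma}\label{lem:icc}
For $n\geq3$, the group $\Gamma_n$ is torsion-free and ICC.
\end{lemma}
\begin{proof}
An HNN extension of a torsion-free group is torsion-free.  Suppose that $g\not\in N$ has a
reduced expression beginning $m_0b_i^{\pm1}$, and pick a basis vector $a\not\in E_i$.  The
geodesic from $N$ to $a^kga^{-k}N$ begins by moving to $a^km_0b_i^{\pm1}N$, and these vertices
are distinct for distinct $k$.  If instead $g$ is a non-trivial element of $N$, then
$g\not\in E_i$ for some $i$, and $b_i^kgb_i^{-k}$ has length $2|k|$.
\end{proof}

\begin{theorem}\label{thm:range}
Let $\lambda\geq1$ be a real number.  Then $\lambda=\Lcb(G)$ for some group $G$ of each of the
following kinds:
\begin{enumerate}
\item a finitely presented torsion-free ICC group, provided that $\lambda$ is rational;
\item a countable torsion-free ICC group;
\item a group with two generators.
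\end{enumerate}
\end{theorem}
\begin{proof}
For $\lambda=1$ take the free group of rank two.  So let $\lambda>1$.  If $\lambda=p/q$, then by
Theorem~\ref{thm:main} and \eqref{eq:product}, the group
$\Gamma_{2q+2}\times\Gamma_{2q+4}\times\cdots\times\Gamma_{2p}$ has constant
$\prod_{k=q+1}^pk/(k-1)=\lambda$.  With Lemma~\ref{lem:icc}, this proves (1).

In general, we claim that there are integers $n_k\geq3$ with
\begin{equation}\label{eq:greedy}
\lambda = \prod_{k=1}^\infty\Big(\frac{n_k}{n_k-2}\Big)^{7^k}.
\end{equation}
Let $\ell(n)=\log(n/(n-2))$, and notice that $\ell(n-1)\leq2\ell(n)$ for $n\geq4$.  Set
$x_1=\log\lambda$.  Given $x_k>0$, let $n_k\geq3$ be least with $7^k\ell(n_k)<x_k$, and put
$x_{k+1}=x_k-7^k\ell(n_k)$.  For all large $k$ we have $n_k\geq4$, and then minimality gives
$x_{k+1}\leq x_k/2$.  So $x_k\rightarrow0$, which is \eqref{eq:greedy}.  The restricted direct
product of $7^k$ copies of $\Gamma_{n_k}$, taken over all $k$, now proves (2).

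For (3), let $G_k=\Gamma_{n_k}\rtimes\Z/n_k$, where the cyclic group rotates the indices.  This
group is generated by three elements $g_{k,1},g_{k,2},g_{k,3}$, namely $a_1$, $b_1$ and the
rotation.  By Lemma~\ref{lem:quotient}, both $G_k$ and its commutator subgroup $G_k'$ have
constant $n_k/(n_k-2)$.  Form the wreath product
\[ W_k = G_k^{\Z/7^k}\rtimes\Z/7^k, \]
and let $\tau_k\in W_k$ be the shift.  Let $\phi_k\in G_k^{\Z/7^k}$ take the values
$g_{k,1},g_{k,2},g_{k,3}$ at the points $0,\,7^{k-1},\,3\cdot7^{k-1}$, and be trivial elsewhere.
Let $G$ be the subgroup of $\prod_kW_k$ generated by $\tau=(\tau_k)$ and $\phi=(\phi_k)$, and let
\[ H = \bigoplus_k\,(G_k')^{\Z/7^k}, \]
which is normal in $\prod_kW_k$.

Put $\phi^j=\tau^j\phi\tau^{-j}$.  Write a non-zero integer as $j=7^{k-1}i$, with $i$ prime to $7$,
and consider the commutator $[\phi,\phi^j]$.  In $W_l$, for $l<k$, the two elements agree.  For
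$l>k$ they have disjoint supports.  Each non-zero residue modulo $7$ is, in exactly one way, a
difference of two elements of $\{0,1,3\}$.  So in $W_k$ the supports meet in exactly one point.
Thus $[\phi,\phi^j]$ is a commutator $[g_{k,p},g_{k,q}]$ placed at a single point of $\Z/7^k$,
and every pair $p\not=q$ arises for some $i$.

Conjugating by powers of $\tau$ moves these commutators to any point of $\Z/7^k$.  At a given
point, the $\phi^j$ take all three generators of $G_k$ as values.  As $G_k'$ is the normal closure
of the commutators of the generators, it follows that $H\subseteq G$.  The $\phi^j$ commute modulo
$H$, so $G/H$ is metabelian.  By Lemma~\ref{lem:quotient}, \eqref{eq:product} and
\eqref{eq:greedy}, we conclude that $\Lcb(G)=\Lcb(H)=\lambda$.
\end{proof}

For a C$^*$-algebra, the Cowling--Haagerup constant is the infimum of those $C$ for which the
identity is a point-norm limit of finite-rank maps of completely bounded norm at most $C$.  For a
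von Neumann algebra, one uses normal maps and the point-weak$^*$ topology.  Haagerup's theorem
\cite{haa} (see also \cite[Section~12.3]{bo}) is that, for a discrete group $G$, the constants of
$C^*_r(G)$ and $VN(G)$ both equal $\Lcb(G)$.

\begin{corollary}
For each real $\lambda\geq1$, there are a separable unital C$^*$-algebra and a II$_1$ factor
$M_\lambda$, with separable predual, whose Cowling--Haagerup constant is $\lambda$.  If
$\lambda>\lambda'$, then $M_\lambda$ does not embed into any amplification of $M_{\lambda'}$.
\end{corollary}
\begin{proof}
Take $C^*_r(G)$ and $VN(G)$, with $G$ as in Theorem~\ref{thm:range}(2).  The constant is unchanged
by tensoring with a matrix algebra, and it does not increase on passing to a corner, or to the
range of a normal conditional expectation.
\end{proof}

Arhancet \cite{arh} has recently shown that $\Lwh$ is also multiplicative for products of discrete
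groups.  Combined with Theorem~\ref{thm:main}, this shows that the groups in
Theorem~\ref{thm:range}(1) and (2) have weak Haagerup constant $\lambda$ as well.  So $\Lwh$ too
has range $[1,\infty]$.

Two questions remain which we cannot answer.  Our proof that Theorem~\ref{thm:upper} is sharp for
$\Gamma_n$ used that the $\theta_i$ are shears, and we do not have a formula for the constant of a
general group of the form \eqref{eq:hnn}.  Also, finitely presented groups can realise only
countably many values, and we have shown that these include the rationals.  Which irrational
numbers, if any, are among them?

\end{document}
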